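\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Quantum speedups for symmetric problems by partial permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
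Aaronson and Ambainis conjectured that quantum algorithms give at most a quadratic saving in queries for any problem that is invariant under permuting the input. Chailloux proved a cubic bound. We prove the conjecture. More generally, we show that the optimal exponent for properties of $p$-uniform hypergraphs is exactly $2p$, so the largest speedup for a graph property in the adjacency matrix model is quartic.

Our approach has two steps: we expand the state of a quantum algorithm in indicator functions of partial permutations, and then show that this expansion can be maintained inside a small random sample of the input. As a further application, we show that testing bipartiteness or expansion of a bounded degree graph on $N$ vertices takes $\Omega(N^{1/3})$ quantum queries.
\end{abstract}

\maketitle

\section{Introduction}

A query problem is symmetric if its answer does not depend on how the input is labeled. Many basic problems in quantum computing are of this kind, including search, counting, collision detection, and testing properties of distributions and graphs. We determine the largest advantage a quantum algorithm can have on such a problem.

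Let $\symm_n$ be the symmetric group on $[n]=\{1,\dots,n\}$ and let $\Sigma$ be a finite alphabet. An \emph{array of order $p$} is a function $x:[n]^p\to\Sigma$. Strings have order $1$ and adjacency matrices have order $2$. A permutation $\pi\in\symm_n$ relabels $x$ by
\[
x^\pi(a_1,\dots,a_p)=x(\pi(a_1),\dots,\pi(a_p)).
\]
For a query algorithm $\AAA$, let $\overline{\AAA}(x)$ be the distribution of its output on $x^\pi$ when $\pi$ is uniformly random. Our main tool is a classical simulation of this distribution.

\begin{theorem}\label{t:simulation}
Let $\AAA$ be a quantum algorithm making $T$ queries to an array of order $p$, and let $1\le r\le n$. There is a randomized algorithm that chooses a uniformly random $r$-element set $S\subseteq[n]$, reads only the restriction of $x$ to $S^p$, and has output distribution within total variation distance
\[
40\,p^2T^2/r
\]
of $\overline{\AAA}(x)$ for every $x$.
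\end{theorem}

The bound does not depend on $n$ or $\Sigma$, and the rate $T^2/r$ is optimal (Proposition~\ref{p:rate}).

Our approach shares its first step with the method of Hamaker and Rhoades~\cite{HR} for permutation statistics. They expand a statistic in indicators $1_{IJ}$ of small partial permutations, use that size is subadditive under products, and average over $\symm_n$ to obtain polynomials in the numbers of short cycles. We use the same indicators to expand the amplitudes of $\AAA$ on $x^\pi$, viewed as statistics of $\pi$. The average we need is a polynomial in the number of fixed points. Its eigenvalues show that the indicators can be used almost as if they were orthonormal coordinates. In these coordinates, each query can be answered from a sample fixed in advance.

Storing a random oracle as a superposition of partial functions is Zhandry's compressed oracle technique~\cite{Z19}. Rosmanis~\cite{Ros} developed a version for permutations using representation theory. For $r=n$, our simulator is Carolan's compressed permutation oracle~\cite{Car}, and our estimates show that it is sound up to order $\sqrt n$ queries. We recall this last fact being announced by Carolan and Majenz, also by means of an explicit isometry. We have not been able to confirm that reference, and we claim no novelty for the case $r=n$. The point of Theorem~\ref{t:simulation} is that $r$ may be far smaller than $n$.

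\begin{definition}
A partial Boolean function $f$ on arrays of order $p$ is \emph{symmetric} if, for each $x$ in its domain and each $\pi\in\symm_n$, the array $x^\pi$ is in its domain and $f(x^\pi)=f(x)$.
\end{definition}

Write $R(f)$ and $Q(f)$ for the randomized and quantum query complexities of $f$ with error $1/3$.

\begin{theorem}\label{t:symmetric}
Every symmetric partial function $f$ on strings satisfies
\[
R(f)=O(Q(f)^2)
\]
with an absolute implied constant. Every symmetric partial function on arrays of order $p$ satisfies $R(f)=O_p(Q(f)^{2p})$.
\end{theorem}

Results of this type begin with Aaronson and Ambainis~\cite{AA}, who answered a question of Watrous. For strings, they proved a bound with exponent $7$, up to logarithms, assuming $f$ is also invariant under permutations of $\Sigma$. They obtained exponent $2$ for $\Sigma=\{0,1\}$ and conjectured it for all alphabets. Chailloux~\cite{Cha} removed the second symmetry and lowered the exponent to $3$. Ben-David, Childs, Gily\'en, Kretschmer, Podder and Wang~\cite{BCG} extended his argument to get exponent $3p$ for $p$-uniform hypergraphs. They asked for the true exponent for graphs, which lay between $2$ and $6$. These are the best previous bounds we know of.

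The arguments in~\cite{Cha,BCG} replace $\pi$ by a random function with a range of size $r$, following Zhandry~\cite{Z12}. Collision finding detects this replacement in $O(r^{1/3})$ queries, so that method cannot give a better exponent. Simulations from quadratically many copies of a state are known for reflections, block encodings and state preparation oracles~\cite{JLS,WZ,TWZ}. They are close in spirit to Theorem~\ref{t:simulation}, but those oracles do not give access to the individual entries of a fixed input.

Grover search shows that the exponent $2$ is optimal for strings. The other exponents are optimal as well.

\begin{theorem}\label{t:separation}
For every $p\ge2$ and $\varepsilon>0$, there are partial properties $f_n$ of $p$-uniform hypergraphs on $n$ vertices with
\[
Q(f_n)=O(\sqrt n\,\log^4 n)\qquad\text{and}\qquad R(f_n)=\Omega(n^{p-\varepsilon}).
\]
\end{theorem}

Finally, we consider bounded degree graphs given by adjacency lists. Theorem~\ref{t:symmetric} has no analogue in this model, where exponential speedups exist~\cite{BCG}. However, its proof applies to two standard testing problems.

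\begin{theorem}\label{t:bounded}
Let $N$ be even. For graphs on $N$ vertices with maximum degree at most $4$, each of the following tasks takes $\Omega(N^{1/3})$ quantum adjacency list queries:
\begin{enumerate}
\item distinguishing bipartite graphs from graphs that cannot be made bipartite by deleting $N/10$ edges;
\item distinguishing graphs with vertex expansion at least $1/16$ from disjoint unions of two graphs on $N/2$ vertices.
\end{enumerate}
\end{theorem}

Ambainis, Childs and Liu~\cite{ACL} test bipartiteness with $N^{1/3}$ queries up to logarithmic factors, so the exponent in (1) is sharp. They proved a lower bound with exponent $1/4$ for expansion and left a lower bound for bipartiteness as an open problem.

\subsection*{Organization}
Section~\ref{s:background} reviews partial permutations, representations and query algorithms. Section~\ref{s:sampling} constructs our coordinates and proves the key estimate. We deduce Theorems~\ref{t:simulation} and~\ref{t:symmetric} in Section~\ref{s:symmetric}. Theorems~\ref{t:separation} and~\ref{t:bounded} are proved in Section~\ref{s:lower}, and Section~\ref{s:final} lists open problems.

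\section{Background}\label{s:background}

Write $(n)_t=n(n-1)\cdots(n-t+1)$. Inner products are linear in the second argument.

\subsection{Partial Permutations}
A \emph{partial permutation} $\alpha=(I,J)$ of \emph{size} $|\alpha|=t$ is a bijection between $t$-element subsets $I=\dom\alpha$ and $J=\im\alpha$ of $[n]$. Its indicator $1_\alpha=1_{IJ}$ takes the value $1$ on permutations extending $\alpha$ and $0$ on all others. For $j\notin\dom\alpha$ and $i\notin\im\alpha$, let $\alpha+ji$ be the extension of $\alpha$ sending $j$ to $i$.

Let $L$ be the space of complex functions on $\symm_n$, with the inner product given by the uniform probability measure. Then $v_\alpha=\sqrt{(n)_{|\alpha|}}\,1_\alpha$ is a unit vector, and for $j\notin\dom\alpha$ we have
\begin{equation}\label{e:extend}
v_\alpha=\frac1{\sqrt{n-|\alpha|}}\sum_{i\notin\im\alpha}v_{\alpha+ji}.
\end{equation}
Let $L_{\le t}$ be the span of the $1_\alpha$ with $|\alpha|\le t$. Its elements have \emph{degree at most $t$}. A product $1_\alpha1_\beta$ is either $0$ or $1_{\alpha\cup\beta}$, so degree is subadditive under products.

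\subsection{Representations}
We use three standard facts; see~\cite{Sag}. For a partition $\lambda\vdash n$, let $V^\lambda$ be the corresponding irreducible representation and $f^\lambda$ its dimension.
\begin{itemize}
\item Under left and right multiplication, $L=\bigoplus_\lambda L_\lambda$ with $L_\lambda\cong V^\lambda\otimes V^\lambda$.
\item The restriction of $V^\lambda$ to $\symm_{n-1}$ is $\bigoplus_\nu V^\nu$, where $\nu$ runs over the partitions obtained by removing one box from $\lambda$ (the branching rule).
\item The dimension $f^\lambda$ is $n!$ divided by the product of the hook lengths of $\lambda$.
\end{itemize}
Write $\lambda=(n-t,\mu)$ with $\mu\vdash t$, and call $t$ the \emph{level} of $\lambda$. Let $\mu'_b$ be the length of column $b$ of $\mu$. The hooks of $\lambda$ below the first row are those of $\mu$, so
\begin{equation}\label{e:F}
F(\lambda):=\binom nt\frac{f^\mu}{f^\lambda}=\prod_{b=1}^{\mu_1}\left(1+\frac{\mu'_b}{\lambda_1-b+1}\right).
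\end{equation}

\subsection{Query Algorithms}
A quantum algorithm acts on a space $\HH=\mathbb C^{[n]^p}\otimes\HH'$. It alternates unitaries that do not depend on $x$ with \emph{queries}
\[
O_x:\ \ket a\otimes z\ \mapsto\ \ket a\otimes U_{x(a)}z,
\]
and ends with a measurement. We allow the $U_y$, for $y\in\Sigma$, to be any unitaries on $\HH'$ and to vary from query to query. This includes the usual oracle, its inverse and its controlled versions.

The matrix entries of $O_{x^\pi}$ have degree at most $p$ as functions of $\pi$. Thus a query or its inverse raises the degree of the amplitudes by at most $p$, as in the polynomial method~\cite{BBC}.

\section{Sampling for Partial Permutations}\label{s:sampling}

In this section we encode a function on $\symm_n$ as a superposition of partial permutations whose images lie in a sample $S$. We then show that any value $\pi(j)$ can be exposed, with small error, without changing $S$.

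\begin{proposition}\label{p:frame}
The space $L_{\le t}$ is the sum of the $L_\lambda$ of level at most $t$. If $\lambda$ has level $t$ and $\phi\in L_\lambda$, then
\[
\sum_{|\alpha|=t}\ip{v_\alpha}{\phi}\,v_\alpha=F(\lambda)\,\phi .
\]
\end{proposition}

The first assertion is well known; see~\cite{EFP}.

\begin{proof}
Let $G_t\phi$ denote the sum on the left. The kernel of $G_t$ is
\[
\sum_{|\alpha|=t}v_\alpha(\pi)v_\alpha(\sigma)=(n)_t\binom{m_1(\pi^{-1}\sigma)}{t},
\]
where $m_1$ counts fixed points. This is a class function of $\pi^{-1}\sigma$, so $G_t$ is a scalar on each $L_\lambda$.

To find the scalar, write $G_t=\sum_{|I|=t}P_I$, where $P_I$ collects the terms with domain $I$. The operator $P_I$ averages over right multiplication by the pointwise stabilizer of $I$. By the branching rule, its rank on $V^\lambda$ is positive exactly when $\lambda_1\ge n-t$, and equals $f^\mu$ when $\lambda=(n-t,\mu)$. Taking traces gives the scalar $F(\lambda)$ in the latter case. By~\eqref{e:extend} the range of $G_t$ is $L_{\le t}$, which gives the first assertion.
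\end{proof}

Fix $r\le n$. Let $\KK$ have an orthonormal basis $\ket{S,\alpha}$, where $S\subseteq[n]$ has $r$ elements and $\alpha$ is a partial permutation with $\im\alpha\subseteq S$. For $|\alpha|\le r$, the vectors
\[
u_\alpha=\binom{n-|\alpha|}{r-|\alpha|}^{-1/2}\sum_{S\supseteq\im\alpha}\ket{S,\alpha}
\]
are orthonormal. Define $W:L\to\KK$ by
\begin{equation}\label{e:W}
W\phi=F(\lambda)^{-1/2}\sum_{|\alpha|=t}\ip{v_\alpha}{\phi}\,u_\alpha
\qquad(\phi\in L_\lambda,\ \lambda\text{ of level }t\le r),
\end{equation}
and by $0$ on levels above $r$. By Proposition~\ref{p:frame}, $W$ is a contraction that is isometric on $L_{\le r}$. The construction commutes with relabeling the domain or the image, so it makes sense for bijections between any two $n$-element sets.

We also need a version of $W$ in which the values of $\pi$ on a set $A$ are visible, where $|A|\le r$. For $\gamma$ with domain $A$, let $\phi^\gamma$ be the restriction of $\phi$ to the extensions of $\gamma$. These extensions are the bijections $[n]\setminus A\to[n]\setminus\im\gamma$. Let $W^\gamma$ be the map~\eqref{e:W} for these bijections with sample size $r-|A|$, and let $\iota_\gamma\ket{S,\alpha}=\ket{S\cup\im\gamma,\alpha\cup\gamma}$. Set
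\begin{equation}\label{e:WA}
W_A\phi=\frac1{\sqrt{(n)_{|A|}}}\sum_{\dom\gamma=A}\iota_\gamma W^\gamma\phi^\gamma .
\end{equation}
Thus $W_\varnothing=W$. The summands are orthogonal, $\|\phi\|^2$ is the average of the $\|\phi^\gamma\|^2$, and restriction does not raise degree. Hence $W_A$ is a contraction that is isometric on $L_{\le r-|A|}$.

If $g(\pi)$ depends only on $\pi|_A$, then multiplying $\phi$ by $g$ multiplies each $\phi^\gamma$ by a constant. Therefore
\begin{equation}\label{e:intertwine}
W_A(g\phi)=D_g\,W_A\phi,
\end{equation}
where $D_g$ multiplies $\ket{S,\alpha}$ by $g(\alpha|_A)$ whenever $A\subseteq\dom\alpha$.

Next we define an operator that passes between these encodings. Fix $j\in[n]$. For each basis vector $\ket{S,\beta}$ with $j\notin\dom\beta$ and $|\beta|<r$, put
\[
\ket{S,\beta,+}=\frac1{\sqrt{r-|\beta|}}\sum_{i\in S\setminus\im\beta}\ket{S,\beta+ji}.
\]
Let $C_j$ exchange each such $\ket{S,\beta}$ with $\ket{S,\beta,+}$ and fix the orthogonal complement of all these vectors. Then $C_j$ is a self-adjoint unitary, and it does not change $S$.

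\begin{lemma}\label{l:swap}
Let $j\notin\dom\beta$ and $s=|\beta|<r$.
\begin{enumerate}
\item We have $C_ju_\beta=(n-s)^{-1/2}\sum_{i\notin\im\beta}u_{\beta+ji}$.
\item If $y=\sum_{i\notin\im\beta}z_iu_{\beta+ji}$ with $\sum_iz_i=0$, then
\[
\left(1-\frac1{r-s}\right)\|y\|^2\le\ip{y}{C_jy}\le\|y\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (1) are the unit vector with equal positive coefficients on all basis vectors of the form $\ket{S,\beta+ji}$.

For (2), note that $y$ is orthogonal to each $\ket{S,\beta}$. Hence
\[
\ip y{C_jy}=\|y\|^2-\sum_S\bigl|\langle S,\beta,+|\,y\rangle\bigr|^2 .
\]
Put $B_1=\binom{n-s-1}{r-s-1}$ and $B_2=\binom{n-s-2}{r-s-2}$. Since $\sum_{i\ne i'}z_i\overline{z_{i'}}=-\|y\|^2$, the subtracted sum equals
\[
\frac1{(r-s)B_1}\sum_{S\supseteq\im\beta}\Bigl|\sum_{i\in S\setminus\im\beta}z_i\Bigr|^2
=\frac{B_1-B_2}{(r-s)B_1}\|y\|^2\le\frac{\|y\|^2}{r-s}.\qedhere
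\]
\end{proof}

The following is our key estimate. Abbreviate $W_{\{j\}}$ to $W_j$.

\begin{proposition}\label{p:expose}
Let $r\ge4$. The operator $\Theta=W_j^*C_jW$ preserves every $L_\lambda$. If $\lambda$ has level at most $r/4$, the restriction of $\Theta$ to $L_\lambda$ is self-adjoint with eigenvalues in $[1-4/r,\,1]$.
\end{proposition}

\begin{proof}
Let $\symm_n\times\symm_{n-1}$ act on $L$ and $\KK$, with the first factor relabeling images and samples, and the second relabeling $[n]\setminus\{j\}$ in the domain. The maps $W$, $W_j$ and $C_j$ are equivariant. By the branching rule, $L$ is an orthogonal sum of pairwise non-isomorphic irreducibles $L_{\lambda,\nu}\cong V^\lambda\otimes V^\nu$, where $\nu$ is $\lambda$ with one box removed. By Schur's lemma, $\Theta$ is a scalar $\theta$ on each of them.

Fix a unit vector $\phi\in L_{\lambda,\nu}$, where $\lambda=(n-t,\mu)$ and $t\le r/4$. Then $\theta=\ip{W_j\phi}{C_jW\phi}$. Let $s$ be the level of $\nu$. Each restriction $\phi^\gamma$ with $\dom\gamma=\{j\}$ lies in the $\nu$-isotypic component, so~\eqref{e:WA} becomes
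\begin{equation}\label{e:Wj}
W_j\phi=F(\nu)^{-1/2}\sum_{\substack{|\beta|=s\\ j\notin\dom\beta}}\ \sum_{i\notin\im\beta}\ip{v_{\beta+ji}}{\phi}\,u_{\beta+ji}.
\end{equation}
For $b\le\mu_1$ put $d_b=n-t-b+1$, and note that $d_b>n/2$. There are two cases, according to where the box is removed.

\smallskip
{\bf Case 1:} {\em The box is in the first row, so $s=t$.}

Each $\phi^\gamma$ is orthogonal to all functions of degree less than $t$. Hence $\ip{v_\alpha}\phi=0$ whenever $|\alpha|=t$ and $j\in\dom\alpha$, and only terms with $j\notin\dom\alpha$ occur in~\eqref{e:W}. Applying Lemma~\ref{l:swap}(1), then~\eqref{e:Wj} and~\eqref{e:extend}, gives
\[
\theta=\frac1{\sqrt{F(\lambda)F(\nu)}}\sum_{|\beta|=t}|\ip{v_\beta}\phi|^2=\sqrt{\frac{F(\lambda)}{F(\nu)}}.
\]
By~\eqref{e:F},
\[
1\ge\frac{F(\lambda)}{F(\nu)}=\prod_{b=1}^{\mu_1}\left(1-\frac{\mu'_b}{d_b(d_b+\mu'_b-1)}\right)\ge1-\frac{4t}{n^2}\ge1-\frac1n .
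\]

\smallskip
{\bf Case 2:} {\em The box is in column $b$ of $\mu$, so $s=t-1$.}

For $|\beta|=s$ we have $\ip{v_\beta}\phi=0$. By~\eqref{e:extend}, the coefficients in each inner sum of~\eqref{e:Wj} therefore add to zero. The inner sums for different $\beta$ lie in orthogonal subspaces preserved by $C_j$. Lemma~\ref{l:swap}(2) now shows that $\ip{W_j\phi}{C_jW_j\phi}$ lies in $[1-\frac4{3r},1]$.

Comparing~\eqref{e:W} with~\eqref{e:Wj}, we have
\[
W\phi=\sqrt{F(\nu)/F(\lambda)}\;W_j\phi+y,
\]
where $y$ is a combination of $u_\alpha$ with $|\alpha|=t$ and $j\notin\dom\alpha$. The vector $C_jy$ is supported on partial permutations of size $t+1$, so it is orthogonal to $W_j\phi$. By~\eqref{e:F}, the ratio $F(\nu)/F(\lambda)$ equals $1-1/(d_b+\mu'_b)$. Thus $\theta$ is real and
\[
1\ge\theta\ge\left(1-\frac2n\right)\left(1-\frac4{3r}\right)\ge1-\frac4r .\qedhere
\]
\end{proof}

For example, the constant function $1$ falls under Case 1. Here $W1=u_\varnothing$ is the uniform superposition of all samples, and $C_ju_\varnothing=W_j1$ exactly. This says that a random element of a random sample is a random element of $[n]$. A function of $\pi(j)$ with mean zero falls under Case 2. The loss of order $1/r$ arises there because its mean over $S$ need not vanish.

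\begin{corollary}\label{c:expose}
Let $j\notin A$ and $r-|A|\ge4$. Let $\Theta$ be either $W_{A\cup\{j\}}^*C_jW_A$ or its adjoint. If $\phi$ has degree at most $(r-|A|)/4$, then
\[
\|\Theta\phi-\phi\|\le\frac4{r-|A|}\,\|\phi\| .
\]
\end{corollary}

\begin{proof}
Decompose $L$ according to $\gamma=\pi|_A$. The operator $C_j$ preserves the range of each $\iota_\gamma$. On the summand indexed by $\gamma$, the maps $W_A$, $W_{A\cup\{j\}}$ and $C_j$ are the maps $W$, $W_j$ and $C_j$ for the parameters $n-|A|$ and $r-|A|$. Apply Proposition~\ref{p:expose} to each $\phi^\gamma$.
\end{proof}

\section{Symmetric Problems}\label{s:symmetric}

\subsection{Proof of Theorem~\ref{t:simulation}}
We run the algorithm with $\KK$ in place of $L$. The two runs are compared using the following observation.

\begin{lemma}\label{l:compare}
Let $\xi\in\HH\otimes\KK_1$ and $\psi\in\HH\otimes\KK_2$ be unit vectors, and let $J:\KK_1\to\KK_2$ be a contraction with $\|(1\otimes J)\xi-\psi\|\le\delta$. For any measurement of $\HH$, the outcome distributions in $\xi$ and $\psi$ are within total variation distance $2\delta$.
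\end{lemma}

\begin{proof}
Put $\zeta=(1\otimes J)\xi$. For every operator $0\le E\le1$ on $\HH$,
\[
\ip\xi{E\xi}\ge\ip\zeta{E\zeta}\ge\ip\psi{E\psi}-2\delta .
\]
Apply this to both $E$ and $1-E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:simulation}]
We may assume $T\ge1$ and $r\ge40p^2T^2$, since otherwise there is nothing to prove. Corollary~\ref{c:expose} then applies whenever $|A|<p$ and $\phi$ has degree at most $2pT$, with error at most $\eta\|\phi\|$ for $\eta=5/r$.

The \emph{true run} takes place in $\HH\otimes L$, the space of $\HH$-valued functions of $\pi$. It starts with the constant function $1$ in $L$, and each query acts by $O_{x^\pi}$ at $\pi$. Measuring $\HH$ in its final state $\psi$ gives the distribution $\overline\AAA(x)$.

The \emph{simulated run} takes place in $\HH\otimes\KK$ and starts with $u_\varnothing=W1$ in $\KK$. It replaces each query by the following operations, controlled on the index $a\in[n]^p$. Let $j_1,\dots,j_q$ be the distinct entries of $a$.
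\begin{enumerate}
\item Apply $C_{j_1},\dots,C_{j_q}$ in this order.
\item On $\ket{S,\alpha}$, apply $U_{x(\alpha(a_1),\dots,\alpha(a_p))}$ to $\HH'$ if all these values of $\alpha$ are defined. Otherwise do nothing.
\item Apply $C_{j_q},\dots,C_{j_1}$ in this order.
\end{enumerate}
Let $\xi$ be the final state. No operation changes $S$, and (2) uses $x$ only on $S^p$. Hence the outcome distribution in $\xi$ is the uniform average over $S$ of distributions determined by $S$ and $x|_{S^p}$. A classical algorithm can choose $S$, read $x|_{S^p}$, and sample from the corresponding distribution. It remains to compare $\xi$ with $\psi$.

Pad (1) and (3) with identities so that each has $p$ steps, which we call \emph{moves}. There are $m=2pT$ moves in all. List all the steps of the simulated run as $Y_1,\dots,Y_K$. List the corresponding steps of the true run as $X_1,\dots,X_K$, where a move corresponds to the identity and (2) corresponds to the query.

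Let $V_k:\HH\otimes L\to\HH\otimes\KK$ apply $W_A$, controlled on $a$, where $A$ is the set of positions exposed after step $k$. That is, $A$ grows from $\varnothing$ to $\{j_1,\dots,j_q\}$ during (1), shrinks back during (3), and is empty between queries. If step $k$ is not a move, then
\begin{equation}\label{e:exact}
Y_kV_{k-1}=V_kX_k .
\end{equation}
For (2) this is~\eqref{e:intertwine}, and for the unitaries of $\AAA$ it holds because $V_{k-1}=V_k=1\otimes W$. If step $k$ is a move, Corollary~\ref{c:expose} gives
\begin{equation}\label{e:move}
\|V_k^*Y_kV_{k-1}\phi-\phi\|\le\eta\|\phi\|\qquad\text{for }\phi\in\HH\otimes L_{\le2pT}.
\end{equation}
Every $V_k$ is isometric on this subspace.

Fix a unit vector $\chi\in\HH\otimes L_{\le pT}$. Let $\psi_k$ be the true state after step $k$, and let $\chi_k=X_{k+1}^{-1}\cdots X_K^{-1}\chi$. Both have degree at most $2pT$. Consider the unit vectors
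\[
\widehat\psi_k=(Y_k\cdots Y_1)^{-1}V_k\psi_k,\qquad\widehat\chi_k=(Y_k\cdots Y_1)^{-1}V_k\chi_k .
\]
By~\eqref{e:exact} they change only at moves. At a move,~\eqref{e:move} gives
\[
\|\widehat\psi_{k-1}-\widehat\psi_k\|^2\le2\eta,\qquad
\|\widehat\chi_{k-1}-\widehat\chi_k\|^2\le2\eta,\qquad
|\ip{\widehat\chi_k}{\widehat\psi_{k-1}-\widehat\psi_k}|\le\eta .
\]
Since $\xi=Y_K\cdots Y_1\widehat\psi_0$, we have
\begin{align*}
\ip\chi{(1\otimes W^*)\xi-\psi}&=\ip{\widehat\chi_K}{\widehat\psi_0-\widehat\psi_K}\\
&=\sum_{\text{moves }k}\Bigl(\ip{\widehat\chi_k}{\widehat\psi_{k-1}-\widehat\psi_k}+\ip{\widehat\chi_K-\widehat\chi_k}{\widehat\psi_{k-1}-\widehat\psi_k}\Bigr).
\end{align*}
A move followed by $l$ further moves contributes at most $\eta+2l\eta$ in absolute value. The total is at most $m^2\eta$.

Let $\Pi$ be the orthogonal projection onto $L_{\le pT}$. Since $\psi$ has degree at most $pT$ and $\chi$ was arbitrary,
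\[
\|(1\otimes\Pi W^*)\xi-\psi\|\le m^2\eta=20p^2T^2/r .
\]
Lemma~\ref{l:compare} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:symmetric}]
Let $\AAA$ compute $f$ with $T=Q(f)$ queries. We may assume $T\ge1$. By symmetry, $\overline\AAA(x)$ gives probability at least $2/3$ to $f(x)$ for each $x$ in the domain. Put $r=480p^2T^2$. If $r>n$, read the whole input. Otherwise Theorem~\ref{t:simulation} gives an algorithm that reads $r^p$ entries and is correct with probability at least $7/12$. A majority vote over a constant number of runs shows $R(f)=O(r^p)$.
\end{proof}

\subsection{Examples of Symmetric Problems}
A $p$-uniform hypergraph is an array of order $p$ that is invariant under reordering the coordinates and vanishes on tuples with a repeated entry. A partial property of hypergraphs is then a symmetric function. Goldreich and Trevisan~\cite{GT} showed that a classical tester for a graph property may be replaced by one that inspects a random induced subgraph. The preceding proof gives the same conclusion for quantum testers.

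\begin{corollary}
If a partial graph property can be decided with $T$ quantum adjacency matrix queries, then it can be decided with bounded error by inspecting the subgraph induced on $O(T^2)$ random vertices.
\end{corollary}

A string also represents its empirical distribution on $\Sigma$, and sampling from a long string approximates independent sampling from this distribution. Suppose a property of distributions can be tested with $T$ quantum queries to such a string, whatever its length. Letting the length tend to infinity in Theorem~\ref{t:simulation} shows that $O(T^2)$ independent samples suffice. Classical sample lower bounds therefore yield quantum query lower bounds by taking square roots.

\section{Lower Bounds}\label{s:lower}

\subsection{The optimal exponent}
We use two published results.
\begin{itemize}
\item For every $\varepsilon>0$ there are partial Boolean functions $g$ on $M$ bits with $Q(g)=O_\varepsilon(1)$ and $R(g)=\Omega_\varepsilon(M^{1-\varepsilon})$~\cite{BS,SSW}. Adding unused bits gives such functions for every large $M$.
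\item If exactly one of $n$ items is marked, a unitary algorithm finds it with certainty using $O(\sqrt n)$ queries~\cite{BHMT}.
\end{itemize}
The idea of making a hard function symmetric by writing addresses into its input appears in~\cite{BCG}. In our construction, looking up an address costs about $\sqrt n$ queries, while there are about $n^p$ addresses.

\begin{proof}[Proof of Theorem~\ref{t:separation}]
Let $n$ be large, and put
\[
m=\lfloor n/(10p)\rfloor,\quad\ell=\lceil\log_2(m+1)\rceil,\quad k=\ell+p-2,\quad M=\tbinom mp,\quad\Delta=\tbinom{n-1}{p-1}.
\]
Divide the vertices into \emph{data vertices} named $1,\dots,m$, \emph{markers} $w_1,\dots,w_k$, and \emph{padding vertices}. For $y\in\{0,1\}^M$, let $G_y$ have the following edges.
\begin{itemize}
\item The $p$-sets of data vertices indicated by $y$.
\item The set $\{w_1,\dots,w_{p-2},w_{p-2+b},v\}$, for each data vertex $v$ and each $b\le\ell$ such that bit $b$ of the name of $v$ is $1$.
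\item For each $i$, a fixed collection of sets consisting of $w_i$ and $p-1$ padding vertices, chosen so that $w_i$ has degree $\lfloor(\frac12+\frac i{4k})\Delta\rfloor$.
\end{itemize}
The last choice is possible because a marker lies in fewer than $\Delta/2$ edges of the second kind, and there are more than $3\Delta/4$ sets of $p-1$ padding vertices. Every vertex other than a marker has degree at most $\Delta/4$.

In any copy of $G_y$, the markers are determined by their degrees, and the names of the data vertices are then determined by the edges of the second kind. Thus the isomorphism class of $G_y$ determines $y$. Take $g$ as above with $\varepsilon/p$ in place of $\varepsilon$. Define $f_n(G)=g(y)$ when $G\cong G_y$ and $y$ is in the domain of $g$. Each entry of $G_y$ is a constant or a bit of $y$, so
\[
R(f_n)\ge R(g)=\Omega(n^{p-\varepsilon}).
\]

For the quantum algorithm, first choose $O(k^2\log n)$ random $(p-1)$-sets $B$. By Hoeffding's inequality and a union bound, the following holds with probability $1-o(1)$. For every vertex $v$, the fraction of these $B$ for which $B\cup\{v\}$ is an edge is within $1/(10k)$ of $\deg(v)/\Delta$. On this event, $O(\log^3n)$ queries decide whether a given vertex is $w_i$. Exact search then finds all the markers in $O(\sqrt n\log^4n)$ queries.

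The name of any other vertex can now be read with $\ell$ queries, with padding vertices receiving the name $0$. A query to $y$ is implemented by searching for the $p$ vertices with the required names, querying the corresponding edge, and reversing the searches. This is exact and costs $O(\sqrt n\log n)$ queries. A constant number of such queries computes $g(y)$ with error at most $1/4$.
\end{proof}

\subsection{The optimal error}

\begin{proposition}\label{p:rate}
Let $T\ge2$ and $r\ge T^2$, and let $n$ be sufficiently large. There is a $T$-query quantum algorithm $\AAA$ on $\{0,1\}^n$ such that every randomized $r$-query algorithm differs from $\overline\AAA(x)$ by $\Omega(T^2/r)$ for some $x$.
\end{proposition}

\begin{proof}
Let $\AAA$ perform $T-1$ Grover iterations and output the bit at the resulting position. Put $\theta_0=\pi/(4T-2)$, where $\pi$ now denotes the usual constant. If a fraction $\sin^2\theta$ of the bits are $1$, the output is $0$ with probability $q(\theta)=\sin^2((2T-1)(\theta-\theta_0))$.

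Let $\theta_2=\theta_0+1/(10\sqrt r)$, and define $\theta_1\in[\theta_0,\theta_2]$ by $\tan^2\theta_1=\tan\theta_0\tan\theta_2$. Since $\theta_2\le2\theta_0\le\pi/3$, the derivative of $\log\tan$ varies by a bounded factor on this interval. Hence $\theta_1-\theta_0=\Theta(r^{-1/2})$. So $q(\theta_0)=0$, while $q(\theta_1)$ and $q(\theta_2)$ are $\Theta(T^2/r)$.

Run a classical algorithm with error $\delta$ on a random string with $\lfloor n\sin^2\theta\rfloor$ ones. We may assume it reads $r$ distinct bits. Up to $o(1)$ as $n\to\infty$, it outputs $0$ with probability
\[
h(\theta)=\sum_{k=0}^r\rho_k\sin^{2k}\theta\,\cos^{2(r-k)}\theta
\]
for some $\rho_k\ge0$. Cauchy--Schwarz gives
\[
h(\theta_0)h(\theta_2)\ge\cos^{2r}(\theta_2-\theta_0)\,h(\theta_1)^2\ge0.99\,h(\theta_1)^2 .
\]
As $|h(\theta_i)-q(\theta_i)|\le\delta+o(1)$ for each $i$, this forces $\delta=\Omega(T^2/r)$.
\end{proof}

\subsection{Bounded degree graphs}
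We now let a hidden coloring play the role of the hidden sample. Fix $d\ge1$ and a sign $s=\pm1$, and let $N$ be even. In the \emph{uniform model}, $\sigma_1,\dots,\sigma_d$ are independent uniform elements of $\symm_N$. In the \emph{colored model}, first choose $c\in\{\pm1\}^N$ uniformly subject to $\sum_vc_v=0$. Then choose the $\sigma_h$ independently and uniformly subject to $c_{\sigma_h(v)}=s\,c_v$ for all $v$.

\begin{proposition}\label{p:coloring}
For a quantum algorithm making $T$ queries to the $\sigma_h$ and their inverses, the output distributions in the two models are within total variation distance $O(\sqrt{T^3/N})$.
\end{proposition}

\begin{proof}
We may assume $1\le T\le N^{1/3}$ and that $N$ is large.

Take $r=n$ in Section~\ref{s:sampling}, so that there is only one sample. Inversion preserves each $L_\lambda$ and sends $v_\alpha$ to $v_{\alpha^{-1}}$, so $W$ commutes with inversion. Corollary~\ref{c:expose} therefore also holds with domain and image exchanged, for the same map $W$. For several independent uniform bijections, use the tensor product of the maps $W$, and let the query index select the factor and the direction. Then~\eqref{e:exact} and~\eqref{e:move} still hold, and the proof of Theorem~\ref{t:simulation} applies with $p=1$.

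We use this for the $d$ permutations in the uniform model. We also use it, for each fixed $c$, for the $2d$ bijections between color classes in the colored model. At a cost of $O(T^2/N)$, it remains to compare the two simulated runs.

The first run has a register $\ket\alpha$, where $\alpha=(\alpha_1,\dots,\alpha_d)$ is a tuple of partial permutations. The second has a register $\ket{c,\alpha}$ with $\alpha$ compatible with $c$, and starts in the uniform superposition of all $\ket{c,\varnothing}$. A query has the form $CDC$ in the first run and $C'DC'$ in the second, where $D$ is operation (2) of the simulation and depends only on $\alpha$.

Let $J\ket\alpha$ be the normalized sum of the $\ket{c,\alpha}$ over all compatible $c$, or $0$ if there are none. Then $J$ is a contraction, commutes with $D$, and takes the first initial state to the second. Each application of $C$ adds at most one pair to $\alpha$. We claim that
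\begin{equation}\label{e:color}
\|C'J-JC\|=O(\sqrt{T/N})
\end{equation}
on tuples of total size at most $2T$. Summing over the $2T$ applications and using Lemma~\ref{l:compare} will prove the proposition.

By symmetry, consider a forward query to $\sigma_h$ at $j$. Both spaces split into orthogonal blocks indexed by tuples $\beta$ with $j\notin\dom\beta_h$, and $C$, $C'$ and $J$ respect the blocks. Fix $\beta$ of total size at most $2T$. If no coloring is compatible with $\beta$, then $J$ vanishes on its block. Otherwise let $c$ be a uniformly random compatible coloring, and regard vectors in the second space as random vectors with the $L^2$ norm.

Let $e_0=\ket\beta$. For $i\in\Omega=[N]\setminus\im\beta_h$, let $e_i$ be the basis vector obtained by adding $j\mapsto i$ to $\beta_h$. Put $\Omega_c=\{i\in\Omega:c_i=s\,c_j\}$, which has $N/2-O(T)$ elements. On this block $C=1-ww^*$ and $C'=1-w_cw_c^*$, where
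\[
w=e_0-\frac1{\sqrt{|\Omega|}}\sum_{i\in\Omega}e_i,\qquad
w_c=e_0-\frac1{\sqrt{|\Omega_c|}}\sum_{i\in\Omega_c}e_i .
\]
Also $Je_0=e_0$ and $Je_i=g_ie_i$, where $g_i=\mathbf 1\{i\in\Omega_c\}/\sqrt{\PP[i\in\Omega_c]}$, read as $0$ if the probability vanishes. For a unit vector $\xi$ in the block,
\begin{equation}\label{e:two-terms}
(C'J-JC)\xi=\ip w\xi\,(Jw-w_c)+w_c\sum_{i\in\Omega}\xi_i\left(\frac{g_i}{\sqrt{|\Omega_c|}}-\frac1{\sqrt{|\Omega|}}\right).
\end{equation}

Call $i$ \emph{old} if it equals $j$ or occurs in $\beta$, and \emph{new} otherwise. There are $O(T)$ old indices and $\EE g_i^2\le1$. Hence the old indices contribute $O(\sqrt{T/N})$ to the norm of each term of~\eqref{e:two-terms}.

For new $i$, put $z_i=s\,c_ic_j$. These signs are exchangeable and their sum is $O(T)$. So $\EE z_i=O(T/N)$, and $\EE z_iz_{i'}=O(1/N)$ for $i\ne i'$. It follows that $g_i=(1+z_i)(1+O(T/N))/\sqrt2$. Each new coordinate of $Jw-w_c$ is therefore $O(T/N^{3/2})$, and together they have norm $O(T/N)$.

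In the second term, the parenthesis for new $i$ equals $z_i/\sqrt N+O(T/N^{3/2})$. The bound on correlations gives $\EE|\sum_{i\text{ new}}\xi_iz_i|^2=O(1)$. So the new indices contribute $O(1/\sqrt N+T/N)$ to this term. This proves~\eqref{e:color}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bounded}]
Form the multigraph with edges $\{v,\sigma_h(v)\}$, and make it simple by discarding loops and extra copies of edges. An adjacency list query to the simple graph can be implemented with $O(d)$ queries to the permutations and their inverses. In the colored model, the graph is bipartite if $s=-1$. It has no edges between the two color classes if $s=1$.

For the uniform model with $d\ge2$, Friedman's theorem~\cite{Fri} says that with probability $1-o(1)$ every nontrivial adjacency eigenvalue of the multigraph has absolute value at most $2\sqrt{2d-1}+o(1)$. Take $d=2$, so that this bound is below $7/2$.

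Every cut then contains at most $(4+7/2)N/4=15N/8$ of the $2N$ edges. The expected number of discarded edges is $O(1)$. So with probability $1-o(1)$, more than $N/10$ edges must be deleted to make the simple graph bipartite. Likewise, at least $|U|/4$ edges of the multigraph leave any set $U$ with $|U|\le N/2$, so $U$ has at least $|U|/16$ outside neighbors.

An algorithm for either task thus distinguishes the two models with constant advantage. Proposition~\ref{p:coloring} gives $T=\Omega(N^{1/3})$.
\end{proof}

Taking $d$ large, the same proof shows that approximating the maximum cut of a bounded degree graph within any factor better than $1/2$ takes $\Omega(N^{1/3})$ quantum queries.

\section{Final Remarks}\label{s:final}

\subsection{Other groups}
A partial permutation of size at most $n-2$ has equally many even and odd extensions. The acceptance probability of a $T$-query algorithm has degree at most $2pT$, so Theorem~\ref{t:symmetric} remains true for functions invariant only under the alternating group. The primitive groups that allow superpolynomial speedups are described in~\cite{BCG}.

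\begin{problem}
Determine the optimal exponent for functions invariant under a given family of imprimitive permutation groups.
\end{problem}

\subsection{Parallel queries}
A round of $k$ simultaneous queries to a string is one query to an array of order $k$. Theorem~\ref{t:simulation} therefore simulates $T$ such rounds from $O(k^2T^2)$ entries of the string. Parallel Grover search shows that order $kT^2$ entries can be necessary.

\begin{problem}
Do $O(kT^2)$ entries always suffice?
\end{problem}

\subsection{Polynomials}
Our proof uses the unitarity of the algorithm as well as the degree of its amplitudes.

\begin{problem}
Suppose a symmetric partial function on strings is approximated by a polynomial of degree $T$ in the indicators of the events $x(a)=y$, and that this polynomial takes values in $[0,1]$ on all strings. Must its randomized query complexity be $O(T^2)$?
\end{problem}

\end{document}
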